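\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theorem-Main}{Theorem \ref{Thm: Band Sums} (rephrased)}
\newtheorem*{theorem-Pretzel}{Theorem \ref{Thm: Pretzel}}
\newtheorem*{theorem-Positive}{Theorem \ref{Thm: Positive}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\HF}{\mathit{HF}}

\begin{document}

\title{Unknotting Twisted Band Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fusing the components of a link by bands produces a knot, and the linking numbers appear to be lost. We prove that they reappear when the bands are twisted: if every band has enough positive full twists, then the unknotting number of the knot is at least the total linking number of the link. The bound is sharp. We use it to prove the conjecture of Jablan and Sazdanovi\'c on the unknotting numbers of odd pretzel knots whenever the longest strand is long enough. We also find the exact unknotting number of the knots obtained from an arbitrary positive diagram by sufficient twisting at a maximal set of unlinked crossings. The proof compares Hamiltonian flows on spaces of $SU(N)$ representations in which the meridians are close to the identity.
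\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about band sums and crossing changes comes from sutured manifold theory. Gabai \cite{Ga} and Scharlemann \cite{S} used it to prove that genus is superadditive under band sum. Scharlemann and Thompson \cite{ST} and Kobayashi \cite{Ko} showed that a genus one knot with unknotting number one is a doubled knot, and Lackenby \cite{La} studied unknotting by twisting. Taylor's band-taut hierarchies \cite{T} give a common approach to band sums, unknotting arcs and tunnels. These arguments are at their best when there is a single arc or surgery curve to control. They say little about knots which need many crossing changes.

In this paper, we prove a sharp lower bound for the unknotting number $u$ of a band sum whose bands are highly twisted. There is no restriction on the number of crossing changes, on the link, or on how the bands are embedded.

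To state it, let $L = L_0 \cup \dots \cup L_r$ be an oriented link in $S^3$. Attach $r$ disjoint bands to $L$, respecting the orientation, so that surgery along them produces a knot. The link need not be split. Let $K(n_1,\dots,n_r)$ be the knot obtained after $n_j$ full twists are added to the $j$th band. We call it a \defn{twisted band sum} of $L$. A twist is \defn{positive} if it creates two positive crossings between the edges of the band. Our main result is:

\begin{theorem-Main}
There is a number $n_0$, depending on $L$ and the bands, such that if every $n_j \geq n_0$ then
\[
u\big(K(n_1,\dots,n_r)\big) \geq \sum_{i<j} \lk(L_i,L_j).
\]
The same holds if the components of $L$ are partitioned into classes and the sum is taken only over pairs lying in different classes.
\end{theorem-Main}

The right side is the elementary lower bound for the number of crossing changes needed to unlink $L$. Thus, for this purpose, twisting a band many times is as good as cutting it. Some twisting is necessary. The boundary of an annulus can have any linking number, and a band across the annulus turns it into the unknot.

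The first application concerns the pretzel knots $P(a_1,\dots,a_k)$, where $k \geq 3$ and the $a_i$ are positive and odd. Jablan and Sazdanovi\'c conjectured (see \cite{JS} and the formulation in \cite{B}) that if $a_k$ is the largest parameter, then the unknotting number is $(a_1+\dots+a_{k-1})/2$. The signature proves this when $a_1 = \dots = a_{k-1} = 1$. Other known cases are:
\begin{itemize}
\item $P(3,1,3)$, by Lickorish \cite{Li};
\item $P(3,3,3)$ and $P(3,1,1,1,3)$, by Owens \cite{Ow};
\item $P(3,1,\dots,1,b)$ and $P(3,3,3c)$, by Brockway \cite{B}.
\end{itemize}
The difficulty is that these knots have genus $g=(k-1)/2$, however large the $a_i$ are. Bounds which pass through the slice genus are at most $g$. Bounds which do not distinguish a crossing change from a null-homologous twist are at most $2g$ \cite{Lv}. Ito \cite{It} obtained larger bounds for a restricted kind of unknotting sequence. We prove the conjecture for all $k$ and all $a_1,\dots,a_{k-1}$, provided that $a_k$ is large.

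\begin{theorem-Pretzel}
For each odd $k \geq 3$ there is a constant $C_k$ with the following property. Let $a_1,\dots,a_k$ be positive odd integers and let $T = (a_1+\dots+a_{k-1})/2$. Then
\[
T - C_k (T^4/a_k)^{1/3} \leq u\big(P(a_1,\dots,a_k)\big) \leq T.
\]
In particular, the unknotting number is exactly $T$ if $a_k > C_k^3T^4$.
\end{theorem-Pretzel}

The second application starts from any positive diagram. Two crossings of a knot diagram are \defn{linked} if they occur in the cyclic order $a,b,a,b$ along the knot. To \defn{twist a crossing $n$ times} is to replace it by $2n+1$ crossings of the same sign between two oppositely oriented strands.

\begin{theorem-Positive}
Let $\mc{D}$ be a positive knot diagram with $c$ crossings, and let $S$ be a maximal set of pairwise unlinked crossings. If each crossing of $S$ is twisted sufficiently many times, then the resulting knot has unknotting number exactly $(c-|S|)/2$. This number is realized in the twisted diagram.
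\end{theorem-Positive}

Hanaki \cite{H} conjectured that the unknotting number of a positive knot is half of its trivializing number. Theorem \ref{Thm: Positive} proves the conjecture for these knots. It also shows that, once the twisting is large enough, unknotting number is additive for connected sums of them. It is not additive in general \cite{BH}.

We do not prove the pretzel conjecture when the two largest parameters are comparable, and we do not compute the constants. The method also requires all the bands to be twisted in the same direction.

\section{Motivation and Outline}

The closest earlier result is due to Daemi and Scaduto. They define an invariant $\Gamma_K$ from the Chern--Simons filtration on singular instanton homology, and they prove:

\begin{theorem*}[\cite{DS}]
If $K$ has signature $\sigma \leq 0$ and bounds a normally immersed disc in the 4--ball with $s$ positive double points, then $\Gamma_K(-\sigma/2) \leq s/2$.
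\end{theorem*}

We take from their work the principle that a crossing change of one sign costs a bounded amount of action, while a change of the other sign is free. They use traceless $SU(2)$ holonomy. Other holonomies appear in work of Kronheimer and Mrowka \cite{KM} and Imori \cite{Im}. The idea of treating a surgery as a perturbation goes back to Floer \cite{BD}. We work in the symplectic setting, where the perturbations are Goldman's twist flows \cite{Go}, using Lagrangians associated to tangles as in Wehrheim and Woodward \cite{WW}.

Here is the idea of the proof. We send each meridian to a matrix which, up to a scalar, rotates one line of $\C^N$ through a small angle $\theta$. Let $P$ be the holonomy around a band. A full twist in the band is the time one map of the Hamiltonian $h = \frac12|\log P|^2$. For a crossing, $h$ lies between $0$ and $\theta^2$, and it is close to $\theta^2$ when the two lines are orthogonal. For any $X$ in the Lie algebra,
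\[
nh \geq \langle X,\log P\rangle - |X|^2/2n.
\]
The flow of the linear term moves the lines by $\exp X$ as they pass along the band. So, at a cost of order $1/n$, we may give the components of $L$ any lines we like. If these are mutually orthogonal, then the action is close to $\theta^2$ times the total linking number. This action has to be paid for by the crossing changes in any unknotting. The bound is sharp because mutually orthogonal lines make every crossing as expensive as possible, and this is the reason for allowing $N>2$.

The representation space depends on the unknotting and may have enormous dimension. Two facts give uniform estimates. Every non-constant holomorphic sphere or disc has area at least a fixed multiple of $\theta$, which is much larger than $\theta^2$. Also, the generators of the Floer complex we need can be found from one fixed diagram.

Section \ref{Templates} puts the knots into a convenient form. Section \ref{Spaces} describes the representation spaces, and Section \ref{Floer} states the Floer theory that we use. Section \ref{Chords} finds the generators and their actions. The main theorem is proved in Section \ref{Main}, and the applications are in Section \ref{Applications}.

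\section{Templates}\label{Templates}

All knots are oriented. If a disc is transverse to a knot, a \defn{positive twist} along it is a full twist of the strands passing through it, in the direction which gives two oppositely oriented strands two positive crossings. A \defn{crossing disc} meets the knot in two points of opposite sign. Changing a crossing from positive to negative is a negative twist along a crossing disc.

A \defn{box} is a co-oriented disc $\Delta$ transverse to the knot, together with an ordered list of disjoint subdiscs which contain all its intersections with the knot. Disjoint discs can always be joined by bands to make a box, and further discs can be added to the end of the list in the same way.

A \defn{template} consists of:
\begin{enumerate}
\item[(T1)] a trivial knot $U$;
\item[(T2)] a box $\Delta_0$, with discs $D_1,\dots,D_r$, such that $U$ lies in a ball disjoint from the planar surface $\Gamma = \Delta_0 - \bigcup \operatorname{int} D_j$;
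\item[(T3)] crossing discs $B_1,\dots,B_s$, disjoint from each other and from $\Delta_0$.
\end{enumerate}
For integers $n_j \geq 1$ and $t_i$, let $K(\mathbf n,\mathbf t)$ be the result of twisting $U$ a total of $n_j$ times along $D_j$ and $t_i$ times along $B_i$. Put $T = \sum|t_i|$. By (T2), the knot $K(\mathbf n,\mathbf 0)$ is trivial. Hence
\begin{equation}\label{Eq: upper}
u(K(\mathbf n,\mathbf t)) \leq T.
\end{equation}

Fix $N \geq 2$ and let $\PP$ be the space of lines in $\C^N$. Let $\Pi_v$ be orthogonal projection to the line $v$, and set
\[
d(v,w) = 1 - \tr(\Pi_v\Pi_w).
\]
This is $0$ for equal lines and $1$ for orthogonal ones. A \defn{coloring} of a template consists of matrices $A_1,\dots,A_r \in SU(N)$ and a line for each component of $U - \bigcup D_j$. We require that at each point of $U \cap D_j$, the matrix $A_j$ takes the line below $D_j$ to the line above it. If $v_i$ and $v_i'$ are the lines at the two points of $U \cap B_i$, then the \defn{weight} of the coloring is
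\[
F(\mathbf t) = \sum_i t_i \, d(v_i,v_i').
\]

\begin{remark}
When $r=1$ and $N=2$, the weight of a suitable coloring is, up to normalization, a value of the $\eta$-function of Kojima and Yamasaki \cite{KY}.
\end{remark}

\begin{lemma}\label{Lem: Band Template}
Given $L$ and the bands, there are a template and a vector $\mathbf t$ such that $K(n_1,\dots,n_r) = K(\mathbf n,\mathbf t)$ for all $\mathbf n$. For any lines $v_0,\dots,v_r \in \PP$, the template has a coloring of weight $\sum_{i<j}\lk(L_i,L_j)\,d(v_i,v_j)$.
\end{lemma}

\begin{proof}
Let $K = K(0,\dots,0)$. Choose a small crossing disc $D_j$ across the $j$th band, and join these discs into a box $\Delta_0$. The bands connect the components of $L$ in a tree. Number them so that for $i \geq 1$ the $i$th band joins $L_i$ to an earlier component.

Begin with a small circle disjoint from $\Delta_0$, which plays the role of $L_0$. For $i = 1,\dots,r$ in turn, push a thin finger through $D_i$, starting from the part of the curve which plays the role of the earlier component. The tip of the finger plays the role of $L_i$. We can choose the fingers so that the resulting knot $U$ meets $\Delta_0$ in the same points as $K$, in the same order and directions. Since $U$ is isotopic in $S^3-\Gamma$ to the small circle, (T1) and (T2) hold. Cutting the fingers at the discs $D_j$ produces an unlink.

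Outside a collar of $\Delta_0$, the knots $U$ and $K$ are tangles in a ball with the same pairs of endpoints. So $K$ is obtained from $U$ by twists $t_i = \pm1$ along disjoint crossing discs $B_i$ in that ball.

Give the line $v_i$ to the arcs which play the role of $L_i$. Let $A_j$ be any element of $SU(N)$ which takes the line on the lower side of $D_j$ to the line on the upper side. The twists along the $B_i$ turn the unlink into $L$. So the twists which involve both $L_i$ and $L_j$ add up to $\lk(L_i,L_j)$.
\end{proof}

From now on, fix a template and a coloring. Choose one more small disc $D_0$ which meets $U$ once, positively. Enlarge $\Delta_0$ to a box $\Delta$ with discs
\[
D_1,\dots,D_r,\ B_1,\dots,B_s,\ D_0,
\]
in that order. Let $v_*$ be the line that the coloring assigns to $U\cap D_0$. A \defn{constant} is a number which depends only on these data, and $O(\cdot)$ refers to such constants. In particular, constants are independent of $\mathbf n$ and $\mathbf t$.

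\begin{lemma}\label{Lem: Position}
Suppose that $K(\mathbf n,\mathbf t)$ is unknotted by $u$ crossing changes. Then $U$ has a bridge sphere $\Sigma$ which contains $\Delta$ and disjoint crossing discs $E_1,\dots,E_u \subset \Sigma-\Delta$, such that the crossing changes are twists along the $E_i$.
\end{lemma}

\begin{proof}
The crossing changes can be made simultaneously, with the same signs, in thin neighborhoods of disjoint arcs. Slide the arcs off $\Delta$ by moving their points of intersection with $\Delta$ across $\partial\Delta$. This can be done in the complement of $K(\mathbf n,\mathbf t)$. Then push them off the collar of $\Delta$ which contains the twisting. Outside the collar $K(\mathbf n,\mathbf t)$ agrees with $U$, so we obtain crossing discs $E_i$ for $U$.

Add the $E_i$ to the box and isotope the box into a level sphere. Pull each maximum of $U$ that is below the sphere up through it, and each minimum that is above the sphere down through it, along monotone arcs which miss the box.
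\end{proof}

\section{Representation Spaces}\label{Spaces}

\subsection{The symplectic manifold}

Let $G = SU(N)$ and give its Lie algebra the inner product $\langle\xi,\eta\rangle = -\tr(\xi\eta)$. For $v\in\PP$ and small $\theta>0$, put
\[
J(v) = i(\Pi_v - 1/N), \qquad \mc{C}_\pm = \{\exp(\pm\theta J(v)) : v\in \PP\}.
\]
Then $|J(v)-J(w)|^2 = 2d(v,w)$.

Let $\Sigma$ be as in Lemma \ref{Lem: Position}, bounding balls $V_-$ and $V_+$. Choose standard generators $x_1,\dots,x_{2b}$ of $\pi_1(\Sigma-U)$, with product $1$. Number them so that the punctures in each disc are consecutive, the discs come in the order $D_1,\dots,D_r,B_1,\dots,B_s,D_0,E_1,\dots,E_u$, and the other punctures come last. For any of these discs $D$, let $P_D$ be the product of its generators. We choose the direction in which the generators run so that a positive twist along $D$ acts on its generators by $x \mapsto P_DxP_D^{-1}$.

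We use the same letters for the images of these loops in $G$. Oriented meridians of $U$ will be sent to $\mc C_+$. So $x_i$ lies in a class $\mc C_i$, which is $\mc C_+$ for $b$ of the punctures and $\mc C_-$ for the other $b$. Define
\[
\mc N = G^2\times\prod_i \mc C_i, \qquad \Phi(y,x) = [y_1,y_2]\,x_1\cdots x_{2b}, \qquad M = \Phi^{-1}(\zeta)/G,
\]
where $\zeta = e^{2\pi i/N}$. We call $y=(y_1,y_2)$ the \defn{frame}. Whenever we use $M$, we assume that $\theta = 2\pi/\ell$ with $\ell$ an integer coprime to $N$.

Every point of $\Phi^{-1}(\zeta)$ is irreducible. Indeed, on an invariant subspace of dimension $k$, taking determinants shows that $\zeta^k$ is a power of $e^{i\theta}$, and so $N$ divides $k$. Therefore $M$ is a closed manifold. It carries the Atiyah--Bott--Goldman symplectic form $\omega$ \cite{AB,AMM}.

The pairs with $[y_1,y_2]=\zeta$ form a single conjugacy class, with central stabilizer. Fix one such pair $y^0$. Let $\mc R_\pm$ be the set of tuples $x$ which extend over $V_\pm-U$. Since $\pi_1(V_\pm-U)$ is free on $b$ meridians, $\mc R_\pm\cong\PP^b$. The set $\{y^0\}\times\mc R_\pm$ embeds in $M$; call its image $\mc L_\pm$. It has half the dimension of $M$. It is Lagrangian because the cup product which defines $\omega$ vanishes on classes that extend over $V_\pm-U$. The tuples in which all the lines are equal form a copy $\Theta$ of $\PP$ in $\mc L_-\cap\mc L_+$.

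\begin{lemma}\label{Lem: Periods}
There is a number $c_N>0$, depending only on $N$, such that $\omega(\pi_2(M))\subset p\Z$ for $p = c_N\theta$.
\end{lemma}

\begin{proof}
A point of $M$ is a flat $PU(N)$ connection on the surface $\Sigma'$ obtained by adding a handle to $\Sigma-U$. Since $PU(N)$ acts freely on $\Phi^{-1}(\zeta)$, a sphere in $M$ gives a bundle over $S^2\times\Sigma'$ with a flat connection on each slice.

Take the $\ell$-fold cyclic cover of $\Sigma'$ defined by sending $x_i$ to $\pm1$, according to its class, and $y_1,y_2$ to $0$. Fill in the punctures to get a closed surface $\widehat\Sigma$. Each $x_i^\ell$ is central, so the family pulls back and extends to a family of flat connections on $\widehat\Sigma$. Pulling back multiplies the symplectic form by $\ell$. By Chern--Weil theory \cite{AB}, the area of a sphere of flat connections on a closed surface is a fixed multiple of the Pontryagin number of the adjoint bundle over $S^2\times\widehat\Sigma$. Thus $\ell\cdot\omega(\pi_2(M))$ lies in a cyclic group depending only on $N$.
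\end{proof}

\subsection{Flows}

We use the following facts from \cite{AKM}. The space $\mc N$ has a $G$-invariant bivector $\pi$. For a $G$-invariant function $H$, the vector field $\pi^\sharp(dH)$ preserves $\Phi$ and induces the Hamiltonian vector field of $H$ on $M$. Group the factors of $\mc N$ into consecutive blocks, the first being the frame. With suitable sign conventions:
\begin{enumerate}
\item[(P1)] The bivector $\pi$ is the sum of a bivector $\pi_j$ on each block and of the terms $\pm\frac12\sum_a e_a^i\wedge e_a^j$ for $i<j$. Here $\{e_a\}$ is an orthonormal basis of the Lie algebra, and $e_a^j$ is the vector field by which $e_a$ conjugates block $j$.
\item[(P2)] If $P$ is the product of the $x_i$ in block $j$ and $f$ is a function on $G$, then $\pi_j^\sharp(d(f\circ P))$ is conjugation of the block by the average of the left and right gradients of $f$ at $P$.
\end{enumerate}

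When $\theta$ is smaller than a constant, every $P_D$ is close to $1$. We can then define
\[
h_D = \tfrac12|\log P_D|^2.
\]

\begin{lemma}\label{Lem: Flows}
Let $P=(P_1,\dots,P_k)$ be the products for the first $k$ discs in the list. Let $H$ be a smooth invariant function of $(y,P)$ which is constant where $P=(1,\dots,1)$.
\begin{enumerate}
\item The flow of $H$ has the form
\[
\dot y = \Upsilon(y,P), \qquad \dot x = [\xi_j(y,P),x] \ \text{ for $x$ in the $j$th disc, } j \leq k.
\]
It fixes all later punctures. The maps $\Upsilon$ and $\xi_j$ are smooth and depend only on $H$.
\item Where $P=(1,\dots,1)$, we have $\Upsilon=0$, and $\xi_j$ is the gradient of $H$ in the variable $P_j$.
\item For any disc $D$ in the list, the flow of $h_D$ conjugates the generators of $D$ by $\exp(t\log P_D)$ and fixes everything else. Its time one map is the positive twist along $D$.
\end{enumerate}
\end{lemma}

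\begin{proof}
Take as blocks the frame, the $k$ discs, and all remaining punctures. The form of the flow follows from (P1) and (P2). The last block is acted on only through $\sum_i e_a^iH$, which vanishes by invariance.

Where $P=(1,\dots,1)$, the derivative of $H$ in $y$ vanishes, and so does $e_a^iH$ for every block. Only the terms from (P2) remain, which proves (2). Finally, $h_D$ is invariant under conjugation of each block separately, and both gradients of $\frac12|\log|^2$ equal $\log$. This gives (3).
\end{proof}

\begin{lemma}\label{Lem: Cost}
If $B$ is a crossing disc whose punctures have lines $v$ and $w$, then
\[
0\leq h_B\leq\theta^2 \qquad\text{and}\qquad h_B = \theta^2 d(v,w)+O(\theta^3).
\]
\end{lemma}

\begin{proof}
The matrix $P_B$ is the identity on the orthogonal complement of a plane containing $v$ and $w$. On that plane it is a product of two elements of $SU(2)$, each with eigenvalues $e^{\pm i\theta/2}$. By the triangle inequality in $SU(2)$, its eigenvalues are $e^{\pm i\varphi}$ with $0 \leq \varphi\leq\theta$, and $h_B=\varphi^2$. The expansion follows from $\log P_B=\pm\theta(J(v)-J(w))+O(\theta^2)$.
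\end{proof}

\section{Floer Homology in a Window}\label{Floer}

Let $\Omega$ be the component of the space of paths from $\mc L_-$ to $\mc L_+$ which contains the constant paths at $\Theta$. The Lagrangians are simply connected. So by Lemma \ref{Lem: Periods}, every loop in $\Omega$ sweeps out an area in $p\Z$, and the area of every disc with boundary on $\mc L_\pm$ is in $p\Z$. A Hamiltonian $H$ therefore has an \defn{action}
\[
\mc A_H:\Omega\to\R/p\Z,\qquad \mc A_H(\gamma)=\mc A_0(\gamma)+\int_0^1H(\gamma(t))\,dt,
\]
where $\mc A_0$ is the symplectic area, normalized to vanish on $\Theta$. Its critical points are the \defn{chords} of $H$, that is, the flow lines of duration one from $\mc L_-$ to $\mc L_+$ which lie in $\Omega$. If $\gamma_\sigma$ is a smooth family of chords of Hamiltonians $H_\sigma$, then
\begin{equation}\label{Eq: variation}
\frac{d}{d\sigma}\mc A_{H_\sigma}(\gamma_\sigma)=\int_0^1\frac{\partial H_\sigma}{\partial\sigma}(\gamma_\sigma(t))\,dt.
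\end{equation}

Let $I\subset\R$ be an open interval of length less than $p$. We identify it with its image in $\R/p\Z$. If neither endpoint of $I$ is the action of a chord, there is a Floer homology group $\HF^I(H)$ with coefficients in $\Z/2$. It counts Floer strips whose energy is the difference of the actions of their ends, measured in $I$. These strips have energy less than $p$, as do the solutions of the continuation equation for a decreasing homotopy. So no sphere or disc can bubble off, and Floer's construction \cite{F} applies with no monotonicity assumption on $M$; see Chekanov \cite{C} and Oh \cite{Oh}. We use three standard properties.

\begin{enumerate}
\item[(F1)] If the chords are non-degenerate, then $\HF^I(H)$ is the homology of a complex whose basis is the set of chords with action in $I$. For any $H$, and $\alpha<\lambda<\alpha'$, there is a natural map $\HF^{(\alpha,\lambda)}(H)\to\HF^{(\alpha,\alpha')}(H)$. In the non-degenerate case it is induced by the inclusion of a subcomplex. It is an isomorphism if no chord has action in $[\lambda,\alpha')$.
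\item[(F2)] If $H\geq H'$, there is a continuation map $\HF^I(H)\to\HF^I(H')$. These maps compose, and they commute with the maps in (F1). Such a map is an isomorphism if no Hamiltonian on the segment from $H$ to $H'$ has a chord whose action is an endpoint of $I$. (Compare \cite{FH}.)
\item[(F3)] If the chords of $H$ form a closed connected manifold $Z$, the intersection is clean, and their action lies in $I$, then $\HF^I(H)\cong H_*(Z;\Z/2)$ \cite{P}.
\end{enumerate}

\section{Chords}\label{Chords}

\subsection{The test Hamiltonians}

Choose $X_j$ in the Lie algebra with $\exp X_j=A_j$, for $1\leq j\leq r$. Choose also $X_0$ with distinct eigenvalues, such that the function $v\mapsto\langle X_0,J(v)\rangle$ has its maximum $\mu>0$ at $v_*$. We take $X_0$ so small that $\exp X_0$ is close to $1$ and
\begin{equation}\label{Eq: X0}
|\langle X_0,J(v)\rangle|\leq c_N/40 \quad\text{for all } v.
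\end{equation}

The orbit of $y^0$ in $G^2$ is a copy of $PU(N)$. Let $\kappa$ be an equivariant retraction from a tubular neighborhood of this orbit to $PU(N)$, with $\kappa(y^0)=1$. Let $\chi:G^2\to[0,1]$ be an invariant function which is supported in the neighborhood and equals $1$ near the orbit. For $0\leq j\leq r$, put $Z_j(y)=\chi(y)\Ad_{\kappa(y)}X_j$. Define the invariant functions
\begin{align*}
H_D&=\sum_{j=1}^r n_jh_{D_j}, & \Lambda&=\sum_{j=1}^r\langle Z_j(y),\log P_{D_j}\rangle,\\
H_B&=\sum_{i=1}^s t_ih_{B_i}, & Q&=\langle Z_0(y),\log P_{D_0}\rangle-\theta\mu.
\end{align*}
The time one map of $H_D+H_B$ is the twisting which turns $U$ into $K(\mathbf n,\mathbf t)$. The function $\Lambda$ imposes the coloring, and $Q$ will make the chords non-degenerate. From $|Z_j|\leq|X_j|$, inequality \eqref{Eq: X0} and Lemma \ref{Lem: Cost}, we have
\begin{equation}\label{Eq: bounds}
\Lambda\leq H_D+\epsilon,\qquad -p/20\leq Q\leq0,\qquad |H_B|\leq T\theta^2,
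\end{equation}
where $\epsilon=\sum_{j=1}^r|X_j|^2/2n_j$.

\subsection{The return map}

Let $H$ be a linear combination of $\Lambda$, $Q$, $H_B$ and the $h_{D_j}$. By Lemma \ref{Lem: Flows}, its flow involves only the frame and the punctures in $\Delta$. Given a tuple $x$ for these punctures, let $\phi_H(x)$ be the tuple reached at time one from $(y^0,x)$. Let $x^-$ and $x^+$ denote the generators of $\pi_1(\Delta-U)$, pushed below and above $\Delta$. A \defn{solution} for $H$ is a homomorphism $\pi_1(S^3-(U\cup\Delta))\to G$ which sends oriented meridians to $\mc C_+$ and satisfies $x^+=\phi_H(x^-)$. This definition makes sense for every small real $\theta$, and it does not involve $\Sigma$.

A flow line from $\mc L_-$ starts at a unique point $(y^0,x)$ with $x\in\mc R_-$. It ends on $\mc L_+$ exactly when its final tuple lies in $\mc R_+$, since the condition on the final frame then follows from $\Phi=\zeta$. So by van Kampen's theorem, flow lines from $\mc L_-$ to $\mc L_+$ correspond to solutions. This correspondence is a change of generators, and so it also identifies the linearized equations. (For the frame, note that the commutator map is a submersion at $y^0$.)

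Now consider the family
\[
H=\beta\Lambda+\sigma(Q+H_B),\qquad \beta,\sigma\in[0,1].
\]
We treat $\tau=\theta\mathbf t\in\R^s$ as an independent parameter, and write $|\tau|=\sum|\tau_i|=T\theta$.

\begin{lemma}\label{Lem: Return}
There is a constant $\theta_0>0$ such that for $0\leq\theta\leq\theta_0$ and $|\tau|\leq\theta_0$ there is a map $\Psi:\PP\to\PP$, depending smoothly on $(\theta,\tau,\beta,\sigma)$, with the following properties.
\begin{enumerate}
\item For $\theta>0$, solutions correspond to fixed points of $\Psi$, and solutions of the linearized equations correspond to fixed vectors of $d\Psi$. The lines of a solution are smooth functions of the fixed point and the parameters.
\item If $\theta=0$ and $\tau=0$, then $\Psi=\exp(\sigma X_0)$. If also $\beta=1$, the lines determined by the fixed point $v_*$ are those of the coloring.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of a collar of $\Delta$ is a ball which meets $U$ in a tangle. Fix a diagram of this tangle. List its arcs in order along $U$, starting with the arc which leaves $D_0$. By the Wirtinger presentation, a solution is a list of lines $w_0,\dots,w_q$, one for each arc, satisfying
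\[
w_{i+1}=R_iw_i,\qquad i\in\Z/(q+1).
\]
At an undercrossing, $R_i=\exp(\pm\theta J(w_j))$, where $w_j$ belongs to the overpass. At a disc of $\Delta$, the matrix $R_i$ or its inverse is the element by which the flow conjugates the generators of that disc.

Each $R_i$ is a smooth function of the lines and the parameters, even at $\theta=0$. For the terms $\Lambda$ and $Q$, this follows from Lemma \ref{Lem: Flows}(1). For $H_B$, it follows from Lemma \ref{Lem: Flows}(3), because $t_i\log P_{B_i}=\tau_i\cdot\theta^{-1}\log P_{B_i}$ and $\theta^{-1}\log P_{B_i}$ is smooth. When $\theta=0$ and $\tau=0$, Lemma \ref{Lem: Flows}(2) shows that the $R_i$ do not depend on the lines. They are $\exp(\pm\beta X_j)$ at $D_j$ for $j\geq1$, they are $\exp(\sigma X_0)$ at $D_0$, and they are $1$ elsewhere.

Omit the last equation. When $\theta=0$ and $\tau=0$, the other equations determine $w_1,\dots,w_q$ from $w_0$, and the same is true of their linearizations. By compactness and the implicit function theorem, this remains true for small $\theta$ and $\tau$, and the $w_i$ depend smoothly on $w_0$ and the parameters. Define $\Psi(w_0)=R_qw_q$. This proves (1).

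The group $\pi_1(S^3-\Gamma)$ is free on generators dual to the $D_j$, and $U$ is null-homotopic in $S^3-\Gamma$. So the product of the matrices $\exp(\pm\beta X_j)$ along $U$ is $1$. This proves (2).
\end{proof}

We will decrease the constant $\theta_0$ as needed.

\subsection{Actions}

The next lemma says that twisting has no effect before the crossings at the $B_i$ are changed. It is important that the coefficients $m_j$ are allowed to be large.

\begin{lemma}\label{Lem: Split}
Let $\beta\in[0,1]$.
\begin{enumerate}
\item If $\sigma=0$, then $\Psi$ is the identity. The chords of $\beta\Lambda$ form a clean copy of $\PP$.
\item For any real numbers $m_j$, every chord of $\beta\Lambda+\sum_{j=1}^r m_jh_{D_j}$ has action $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T2), we have $\pi_1(S^3-(U\cup\Gamma))=F_r*\Z$. The free group $F_r$ is generated by loops $g_j$ which stay near $\Gamma$ and pass once through $D_j$. The factor $\Z$ is generated by a meridian of $U$. The loop $P_{D_j}$ can be pushed into a small neighborhood of $\Gamma$, missing the ball that contains $U$. It is null-homotopic in $S^3-\Gamma$, and so it is trivial in $F_r*\Z$. On the other hand, by van Kampen's theorem this group is obtained from $\pi_1(S^3-(U\cup\Delta))$ by adding the generators $g_j$ and the relations
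\[
x^+=g_jx^-g_j^{-1}\ \text{ in } D_j \ \ (1 \leq j \leq r), \qquad x^+=x^-\ \text{ in the other discs of }\Delta.
\]

Consider a solution for the Hamiltonian in (2). By Lemma \ref{Lem: Flows}(1), the flow conjugates the generators of each $D_j$, $j \geq 1$, by a common element, and it fixes the other generators. So the solution extends to $F_r*\Z$, and all $P_{D_j}$ with $j\geq1$ equal $1$ at time zero. They remain equal to $1$ along the flow. Hence $\Lambda$, $h_{D_j}$ and $dh_{D_j}$ vanish along the flow line. It is therefore a flow line of $\beta\Lambda$, with the same action.

Conversely, let $v\in\PP$. Define a homomorphism on $F_r*\Z$ by sending $g_j$ to $\exp(\beta X_j)$ and the meridian to $\exp(\theta J(v))$. Then $P_{D_j}=1$ for $j \geq 1$. By Lemma \ref{Lem: Flows}(2), the homomorphism is a solution for $\beta\Lambda$. Its line $w_0$ is obtained from $v$ by applying a fixed word in the generators. At $\theta=0$ the map $v\mapsto w_0$ is unitary, so it is a diffeomorphism for small $\theta$. Thus every point is fixed by $\Psi$, and Lemma \ref{Lem: Return} shows that the intersection is clean.

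These flow lines depend smoothly on $\beta$, and at $\beta=0$ they are the constant paths at $\Theta$. So they lie in $\Omega$. Since $\Lambda$ vanishes along them, \eqref{Eq: variation} shows that their action is $0$.
\end{proof}

\begin{lemma}\label{Lem: Action}
Suppose that $T\geq1$ and $T\theta\leq\theta_0$. Then $\Lambda+Q+H_B$ has exactly $N$ chords, and they are non-degenerate. The action of one of them is represented by a real number $a$ with
\[
a=\theta^2\big(F(\mathbf t)+O(T^2\theta)\big)\qquad\text{and}\qquad|a|\leq\max|Q+H_B|.
\]
\end{lemma}

\begin{proof}
Set $\beta=1$. The map $\Psi$ is close to the identity, and it equals the identity when $\sigma=0$. So, using the Riemannian exponential map of $\PP$, we can write $\Psi(v)=\exp_v(\sigma Y(v))$. The vector field $Y$ is smooth in all the parameters, including at $\sigma=0$.

When $\theta=0$ and $\tau=0$, Lemma \ref{Lem: Return}(2) shows that the zeros of $Y$ are the $N$ eigenlines of $X_0$. They are non-degenerate for every $\sigma\in[0,1]$; at $\sigma=0$, the field $Y$ is the infinitesimal action of $X_0$. Hence, for small $\theta$ and $\tau$, the field $Y$ has exactly $N$ zeros, which are non-degenerate and depend smoothly on $\sigma\in[0,1]$. They give $N$ smooth families of chords of $\Lambda+\sigma(Q+H_B)$. For $\sigma>0$ these are all the chords, and they are non-degenerate. For $\sigma=0$ they are chords of $\Lambda$, and so have action $0$.

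Let $\gamma_\sigma$ be the family which comes from the eigenline $v_*$. By \eqref{Eq: variation}, the action of $\gamma_1$ is represented by
\[
a=\int_0^1\!\!\int_0^1(Q+H_B)(\gamma_\sigma(t))\,dt\,d\sigma.
\]
We estimate the integrand using smooth dependence on $(\theta,\tau)$, and the fact that $\theta+|\tau|\leq2T\theta$. At all times the frame is within $O(\theta)$ of $y^0$. The line $v$ at $D_0$ is within $O(T\theta)$ of $v_*$, and the lines at $B_i$ are within $O(T\theta)$ of those in the coloring. By Lemma \ref{Lem: Cost},
\[
H_B=\theta^2F(\mathbf t)+O(T^2\theta^3).
\]
Also $Q=\theta\big(\langle X_0,J(\kappa(y)^{-1}v)\rangle-\mu\big)$. The expression in parentheses attains its maximum value $0$ when $\kappa(y)^{-1}v=v_*$, so it vanishes to second order there. Thus $Q=O(T^2\theta^3)$.
\end{proof}

\section{From Chords to Crossing Changes}\label{Main}

The next theorem is the general form of our bound. It allows any number of strands to pass through the discs $D_j$.

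\begin{theorem}\label{Thm: Template}
For every colored template there is a constant $C$ with the following property. If $n=\min n_j\geq1$ and $T=\sum|t_i|$, then
\[
u(K(\mathbf n,\mathbf t))\geq F(\mathbf t)-C\,(T^4/n)^{1/3}.
\]
In fact, the right side is a lower bound for the number of changes from positive to negative in any shortest unknotting of $K(\mathbf n,\mathbf t)$.
\end{theorem}

\begin{proof}
We may assume that $T\geq1$. Since $F(\mathbf t)\leq T$ and $(T^4/n)^{1/3}=T(T/n)^{1/3}$, by increasing $C$ we may also assume that $T/n$ is smaller than any given positive constant. Choose $\ell$ coprime to $N$ so that $\theta=2\pi/\ell$ is within a factor of two of $(nT^2)^{-1/3}$. Then
\[
T\theta=O\big((T/n)^{1/3}\big)\qquad\text{and}\qquad\epsilon/\theta=O\big((T/n)^{2/3}\big).
\]
Put $e=p/10$, and recall that $p=c_N\theta$. We may therefore assume that
\begin{equation}\label{Eq: small}
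T\theta\leq\theta_0,\qquad 2T\theta^2\leq e/2,\qquad\epsilon\leq e/2.
\end{equation}

Consider a shortest unknotting. Suppose that it has $u$ crossing changes, of which $u_+$ are from positive to negative. By \eqref{Eq: upper}, $u\leq T$. Choose $\Sigma$ and the discs $E_i$ as in Lemma \ref{Lem: Position}, and form $M$. Let $H_E=\sum\pm h_{E_i}$, where the signs are those of the twists. There are $u_+$ negative signs, so Lemma \ref{Lem: Cost} gives
\begin{equation}\label{Eq: HE}
0\leq H_E+u_+\theta^2\leq T\theta^2.
\end{equation}
Put $\delta=u_+\theta^2+\epsilon$, which is at most $e$. Define
\begin{align*}
H_3&=H_D+e, & H_2&=H_D+H_B+H_E+\delta,\\
H_1&=\Lambda+Q+H_B, & H_0&=\Lambda-e.
\end{align*}
By \eqref{Eq: bounds}, \eqref{Eq: small} and \eqref{Eq: HE}, we have $|Q+H_B|\leq e$ and
\[
H_3\geq H_2\geq H_1\geq H_0.
\]

\textbf{Claim 1:} Every chord of $H_2$ has action $\delta$.

By Lemma \ref{Lem: Flows}(3), the chords correspond to representations of the group of the knot obtained by performing all of the twists. That knot is trivial, so the representations are abelian and all the lines are equal. Each of the discs $D_j$ ($j \geq 1$), $B_i$ and $E_i$ has algebraic intersection number zero with $U$. So all their products $P$ equal $1$. The chords are therefore the constant paths at $\Theta$, where $H_2=\delta$.

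\medskip

Let $I=(-p/4,p/4)$.

\textbf{Claim 2:} The map $\HF^I(H_3)\to\HF^I(H_0)$ is an isomorphism between spaces of dimension $N$.

The Hamiltonians on the segment from $H_3$ to $H_0$ are
\[
\beta\Lambda+(1-\beta)H_D+(1-2\beta)e, \qquad \beta\in[0,1].
\]
By Lemma \ref{Lem: Split}(2), all their chords have action in $[-e,e]$. So the map is an isomorphism, by (F2). By Lemma \ref{Lem: Split}(1) and (F3), its target is $H_*(\PP;\Z/2)$.

\textbf{Claim 3:} Every chord of $H_1$ has action in $(-p/4,\delta]$.

The isomorphism of Claim 2 factors as
\[
\HF^I(H_3)\to\HF^I(H_2)\to\HF^I(H_1)\to\HF^I(H_0).
\]
(If necessary, move the endpoints of $I$ slightly inward to avoid the actions of $H_1$.) By Lemma \ref{Lem: Action}, $H_1$ has only $N$ chords. So all of them have action in $I$, the space $\HF^I(H_1)$ has dimension $N$, and the middle map is onto.

Let $\lambda\in I$ be greater than $\delta$ and not the action of a chord of $H_1$. Let $I'=I\cap(-\infty,\lambda)$. By Claim 1 and (F1), $\HF^{I'}(H_2)\to\HF^I(H_2)$ is an isomorphism. By (F2), it follows that $\HF^{I'}(H_1)\to\HF^I(H_1)$ is onto. So all $N$ chords have action in $I'$. Letting $\lambda$ decrease to $\delta$ proves the claim.

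\medskip

The number $a$ of Lemma \ref{Lem: Action} satisfies $|a|\leq e$, so it is the representative in $I$ of the action of a chord of $H_1$. By Claim 3, $a\leq u_+\theta^2+\epsilon$. Dividing by $\theta^2$ gives
\[
u_+\geq F(\mathbf t)-O(T^2\theta)-O\big(1/(n\theta^2)\big).
\]
By the choice of $\theta$, both error terms are $O\big((T^4/n)^{1/3}\big)$.
\end{proof}

We can now deduce the theorem on band sums.

\begin{theorem}\label{Thm: Band Sums}
Let $K(n_1,\dots,n_r)$ be the twisted band sums of $L$ along a fixed set of bands, and let $v_0,\dots,v_r$ be lines in $\C^N$. There is a number $C'$ such that, if $n=\min n_j\geq1$, then
\[
u\big(K(n_1,\dots,n_r)\big)\geq\sum_{i<j}\lk(L_i,L_j)\,d(v_i,v_j)-C'n^{-1/3}.
\]
In particular, given a partition of the components of $L$, for all large $n$ the unknotting number is at least the sum of $\lk(L_i,L_j)$ over the pairs $i<j$ in different classes.
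\end{theorem}

\begin{proof}
Apply Theorem \ref{Thm: Template} to the template given by Lemma \ref{Lem: Band Template}, for which $\mathbf t$ is fixed. For the last statement, use equal lines within each class and orthogonal lines for different classes. The sum and the unknotting number are then integers, and the error is eventually less than $1$.
\end{proof}

\section{Pretzel Knots and Positive Knots}\label{Applications}

In this section we give two families for which the bound is attained. In the first, the dependence of Theorem \ref{Thm: Template} on $T$ gives a polynomial threshold.

\begin{theorem}\label{Thm: Pretzel}
For each odd $k \geq 3$ there is a constant $C_k$ with the following property. Let $a_1,\dots,a_k$ be positive odd integers and let $T = (a_1+\dots+a_{k-1})/2$. Then
\[
T - C_k (T^4/a_k)^{1/3} \leq u\big(P(a_1,\dots,a_k)\big) \leq T.
\]
In particular, the unknotting number is exactly $T$ if $a_k > C_k^3T^4$.
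\end{theorem}

\begin{proof}
The knot bounds a surface made of two discs and $k$ bands, the $i$th band having $a_i$ half twists. The two edges of each band are oppositely oriented, and all the crossings have the same sign. Since taking the mirror image does not change $u$, we may assume that they are positive.

Let $U=P(1,-1,\dots,1,-1,1)$. Let $D_1$ be a crossing disc across the last band, and let $B_1,\dots,B_{k-1}$ be crossing discs across the others. The first $k-1$ crossings cancel in pairs by Reidemeister moves away from $D_1$. After this, the last band is capped off at both ends. So $U$ is a trivial knot which is split from $\partial D_1$, and we have a template depending only on $k$.

Put $t_i=(a_i-1)/2$ for $i$ odd, $t_i=(a_i+1)/2$ for $i$ even, and $n=(a_k-1)/2$. Then $K(n,\mathbf t)=P(a_1,\dots,a_k)$ and $\sum |t_i|=T$. The upper bound follows as in \eqref{Eq: upper}.

Cutting the last band leaves an even number of bands, each with an odd number of half twists. The boundary then has two components, and each of them runs along every remaining band once. Color the two components by orthogonal lines in $\C^2$. The weight is $\sum t_i=T$. If $a_k\geq3$, then $n\geq a_k/3$ and the lower bound follows from Theorem \ref{Thm: Template}. If $a_k=1$, the lower bound is trivial once $C_k\geq1$.
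\end{proof}

\begin{theorem}\label{Thm: Positive}
Let $\mc{D}$ be a positive knot diagram with $c$ crossings, and let $S$ be a maximal set of pairwise unlinked crossings. If each crossing of $S$ is twisted sufficiently many times, then the resulting knot has unknotting number exactly $(c-|S|)/2$. This number is realized in the twisted diagram.
\end{theorem}

\begin{proof}
Smooth the crossings of $S$ according to the orientation. Since they are pairwise unlinked, the result is a diagram of a link $L$ with $|S|+1$ components. The original knot is recovered by attaching a half-twisted band at each crossing of $S$. Twisting these crossings produces the twisted band sums of $L$.

By maximality, every crossing outside $S$ is linked with a crossing of $S$. It is therefore a crossing between different components of $L$. All crossings are positive, so
\[
\sum_{i<j}\lk(L_i,L_j)=(c-|S|)/2.
\]
Theorem \ref{Thm: Band Sums} gives the lower bound.

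The upper bound is the layering argument for trivializing numbers in \cite{H}. Number the components so that each $L_i$ with $i\geq1$ is joined by a band to exactly one earlier component. For $i<j$, there are exactly $\lk(L_i,L_j)$ crossings at which $L_i$ passes over $L_j$. Change all of them. No component crosses itself, so the components are now simple closed curves lying at increasing heights. The highest one bounds a disc whose interior misses the other components and the bands, and it meets only one band. Retract this disc together with its band. Repeating this shows that the knot is trivial.
\end{proof}

\end{document}
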